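\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,amssymb,latexsym}

\title{Constant mean curvature surfaces \\ with prescribed limit set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\RR}{\mathbb R}
\newcommand{\del}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\begin{document}
\maketitle

\begin{abstract}
Apart from one borderline family, we determine which closed subsets of the sphere at infinity are limit sets of properly embedded surfaces of nonzero constant mean curvature in $\RR^3$. The only obstruction is a balancing condition; the set need not have any regularity.
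\end{abstract}

\section{Introduction}

Let $M \subset \RR^3$ be a connected, noncompact, properly embedded surface with constant nonzero mean curvature. We call $M$ a CMC surface, and scale so that $H=1$, as for the unit sphere. The {\it limit set} $\Lambda(M) \subset S^2$ consists of all limits of $x_j/|x_j|$, where $x_j \in M$ and $|x_j| \to \infty$. It is closed and nonempty, and is the Euclidean counterpart of the asymptotic boundary of a surface in hyperbolic space.

The behaviour of $M$ at infinity is well understood when its topology is finite. Meeks \cite{Me} proved that each end then lies in a solid cylinder, and Korevaar, Kusner and Solomon \cite{KKS} that it converges to a Delaunay unduloid. Hence $\Lambda(M)$ is the finite set of directions of the ends, and by the balancing formula of \cite{KKS} some combination of these directions with positive coefficients vanishes. Accordingly, we say that a closed set $\Lambda \subset S^2$ is {\it balanced} if the origin lies in the relative interior of its convex hull. Equivalently, any closed hemisphere which contains $\Lambda$ contains it in its boundary circle.

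Large families of examples were first constructed by Kapouleas \cite{K}, who joined unit spheres by small necks along a balanced graph. Other gluing constructions are due to Mazzeo, Pacard and Pollack \cite{MP}, \cite{MPP1}, \cite{MPP2}, and to Traizet \cite{T}. Breiner and Kapouleas \cite{BK} obtained many embedded examples, and Kleene \cite{Kl} has constructed embedded ones with prescribed finite topology. In these constructions the directions of the ends are usually prescribed only approximately. Embeddedness is also a serious restriction, since two strings of spheres which leave the same sphere at an angle of less than $60^\circ$ must overlap.

We consider here the asymptotic boundary problem: which closed sets are limit sets of CMC surfaces? As far as we know, this has been open even for finite sets.

\begin{theorem}
Every nonempty closed balanced set $\Lambda \subset S^2$ is the limit set of a CMC surface. If $\Lambda$ is finite, this surface can be chosen with finite topology.
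\end{theorem}

For example, $K \cup (-K)$ is balanced for every closed $K$. Thus a limit set can be a Cantor set, and can have any Hausdorff dimension in $[0,2]$. We do not prescribe the number of ends pointing in a given direction.

The balancing formula is not available for surfaces of infinite topology. Nevertheless, the hypothesis of Theorem 1 is very nearly necessary, with no assumption on topology, curvature or area growth.

\begin{theorem}
Suppose that the limit set of a CMC surface lies in a closed hemisphere with boundary circle $C$. Then either it is contained in $C$, or it contains a closed half of $C$.
\end{theorem}

Call $\Lambda$ {\it borderline} if it lies in exactly one closed hemisphere and contains a closed half of the boundary circle of this hemisphere.

\begin{corollary}
A nonempty closed set $\Lambda \subset S^2$ which is not borderline is the limit set of a CMC surface if and only if it is balanced. This applies in particular to every closed set containing no half of a great circle.
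\end{corollary}

We do not decide the borderline case.

The surfaces in Theorem 1 are obtained by attaching an infinite sequence of networks of spheres, farther and farther out and with smaller and smaller necks. Infinite gluing schemes of this general type were used by Schoen \cite{S} for the singular Yamabe problem and by Mart\'{\i}n and White \cite{MW} for minimal surfaces in hyperbolic space. From \cite{K} we take the method of solving modulo the translations of each sphere and then using balancing. The insertion of a catenoid at a point of tangency, and the weighted spaces adapted to it, follow \cite{MP} and \cite{MPP1}.

Two further points are needed here. First, no later step may change the direction of an existing end, so we prove a gluing theorem in which the forces of all ends are prescribed exactly. Second, a ray attached far from the origin sweeps out an arc of directions, and these arcs accumulate on the limit set. New rays must therefore be nearly parallel to old ones, in spite of the $60^\circ$ restriction. We achieve this by hanging each of them from a bridge between two old ends.

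In \S 2 we review forces and the Jacobi operator and state the gluing theorem. The approximate solution, the linear estimates and the nonlinear problem are treated in the next three sections. Theorem 1 is proved in \S 6, and Theorem 2 and Corollary 1 in \S 7. The borderline case is discussed in \S 8.

\section{Preliminaries}

A CMC surface $M$ bounds an open set $\Omega$ into which its mean curvature vector points. We let $N$ be the outward unit normal. A normal variation $\phi N$ of any surface changes $H$ by $-\frac12 J\phi$, where $J = \Delta + |A|^2$ is the Jacobi operator.

\subsection{Forces and Delaunay ends}

Let $\gamma$ be a loop on an oriented immersed surface, with unit conormal $\eta$. Let $K$ be a surface spanning $\gamma$, oriented so that it closes up the side of $\gamma$ out of which $\eta$ points. For any Killing field $Y$, set
\[
\calF_\gamma(Y) = \int_\gamma \la \eta, Y\ra - 2 \int_K \la n_K, Y \ra .
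\]
By the divergence theorem, for any compact piece $S$ of the surface,
\begin{equation}
\sum_{\gamma \subset \del S} \calF_\gamma(Y) = -2 \int_S (H-1)\, \la N, Y\ra .
\label{eq:flux}
\end{equation}
The translations determine a vector $F(\gamma)$, the {\it force}, and the rotations about a point $x$ determine the torque about $x$. If $F(\gamma) \neq 0$, the points about which the torque is parallel to $F(\gamma)$ form a line in the direction of $F(\gamma)$, called the {\it axis} of $\gamma$. When $H = 1$, the force and the axis depend only on the homology class of $\gamma$.

By \cite{KKS}, each end of a CMC surface of finite topology converges exponentially to an unduloid. Its force is $2\pi\rho(1-\rho)\,\omega$, where $\rho \in (0,1/2]$ is the neck radius and $\omega$ the direction of the end. Its axis is the axis of the unduloid. The forces of the ends add up to zero.

\begin{lemma}
There is a $\kappa \in (0,1)$ with the following property. Let $E$ be an end with direction $\omega$ and force of length less than $\kappa$. Then every sufficiently distant period of $E$ contains a band of positive curvature which the Gauss map takes diffeomorphically, with uniform bounds, onto $\{d \in S^2 : |\la d,\omega\ra| \leq 0.45\}$. For $x$ in this band, the unit balls centered at $x + (2i-1)N(x)$, $i \geq 1$, meet $E$ only at $x$.
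\label{le:feet}
\end{lemma}
{\bf Proof:} As $\rho \to 0$ the unduloid converges to a string of unit spheres, smoothly away from the points of tangency. The assertions hold for this string because $0.45 < \cos 60^\circ$, and they are stable under small perturbations. \hfill $\Box$

\subsection{Regular surfaces}

Suppose that $M$ has finite topology and $k$ ends, none of them asymptotic to a cylinder. Let $t$ be the axial coordinate on the ends, and fix $\mu > 0$ sufficiently small. We use the following facts from the deformation theory of Kusner, Mazzeo and Pollack \cite{KMP}, cf.\ also \cite{MPP1}, \cite{MPP2}.

Each asymptotic unduloid belongs to a $6$-dimensional family, obtained by rigid motions and by changing the neck radius. Making these changes outside any given compact set, and then taking a normal graph, we obtain immersions $X_{p,u}$ for small $p \in \RR^{6k}$ and $u \in e^{-\mu t}\calC^{2,\al}$. The map $(p,u) \mapsto H(X_{p,u}) - 1 \in e^{-\mu t}\calC^{0,\al}$ is smooth. Let $W$ be the space of normal components of the derivatives of $X_{p,0}$ at $p=0$; its elements grow at most linearly. Then:
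\begin{itemize}
\item Jacobi fields in $L^2$ decay exponentially, and Jacobi fields of polynomial growth lie in $e^{-\mu t}\calC^{2,\al} \oplus W$;
\item if $M$ is {\it nondegenerate}, i.e.\ has no nonzero Jacobi field in $L^2$, then $J$ maps $e^{-\mu t}\calC^{2,\al} \oplus W$ onto $e^{-\mu t}\calC^{0,\al}$.
\end{itemize}

\begin{definition}
$M$ is regular if it is nondegenerate, and if any $k$ vectors with sum zero are the variations of the forces of the ends induced by some Jacobi field of polynomial growth.
\end{definition}

Let $\gamma_i$ be a loop around the $i$-th end, and let $\dot F_i(\phi)$ be the variation of $F(\gamma_i)$ induced by $\phi$. If $M$ is regular, the map
\begin{equation}
e^{-\mu t}\calC^{2,\al} \oplus W \ni \phi \longmapsto \big(J\phi, \dot F_1(\phi), \ldots, \dot F_{k-1}(\phi)\big) \in e^{-\mu t}\calC^{0,\al} \oplus \RR^{3k-3}
\label{eq:reg}
\end{equation}
is surjective. Its kernel is finite dimensional, so it has a bounded right inverse.

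\subsection{Networks of spheres}

Let $M$ be either regular or empty.

\begin{definition}
A network on $M$ is a family of closed unit balls, with a weight $w_e > 0$ at each {\rm contact} $e$, i.e.\ at each point where two balls touch or a ball touches $M$, such that:
\begin{enumerate}
\item[(i)] The interiors of the balls are disjoint from each other and from $\Omega$. Each ball touches $M$ at most once, and $M$ has positive curvature there.
\item[(ii)] The family consists of a finite {\rm core} and finitely many {\rm rays}. A ray with direction $d$ is formed by the balls centered at $x + 2id$, $i \geq 1$, where $x$ is the center of a core ball. Each ball of a ray touches only its two neighbours.
\item[(iii)] Each ball is balanced: the sum over its contacts of $w_e$ times its outward normal vanishes.
\item[(iv)] The union of the core and $\Ob$ is connected. No nonzero system of real weights which vanishes on the contacts of the rays balances all the core balls.
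\item[(v)] If two of the rays and ends of $M$ have the same direction, their axes are more than $10$ apart.
\end{enumerate}
\end{definition}

By (iii), the weight is constant along each ray. Let $\Sigma$ be the disjoint union of $M$ and the boundary spheres of the balls.

\begin{proposition}
Fix a network on $M$. Let $F_i$ be the forces of the ends of $M$, and let $F_i^\e = F_i + O(\e)$ be vectors such that
\begin{equation}
\sum_i F_i^\e + 2\pi\e \sum_{\rm rays} w\, d = 0 .
\label{eq:total}
\end{equation}
For small $\e > 0$ there is a regular CMC surface $M_\e$ which has one end with force $F_i^\e$ for each end of $M$, one end with force $2\pi \e\, w\, d$ for each ray, and no other ends. As $\e \to 0$:
\begin{itemize}
\item $M_\e$ converges to $\Sigma$, smoothly and with multiplicity one on compact sets away from the contacts;
\item the axes of its ends converge to the axes of the ends of $M$ and of the rays;
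\item each point $x$ of either $M_\e$ or $\Sigma$ lies within $o(1)(1+|x|)$ of the other surface, uniformly in $x$.
\end{itemize}
\label{pr:glue}
\end{proposition}

The proof occupies the next three sections. Constants there may depend on $M$ and on the network, but not on $\e$.

\section{The approximate solution}

Orient each contact $e$ by a unit normal $d_e$; on a ray, we take this to be the direction of the ray. Use coordinates $(y,z) \in \RR^2 \times \RR$ centered at $e$, with $d_e = \del_z$. For some small fixed $r_0$, the two surfaces which touch at $e$ are graphs $z = f_\pm(y)$ over $|y| \leq 5r_0$. The Hessians $A_\pm = \nabla^2 f_\pm(0)$ satisfy $A_+ > 0 > A_-$.

Let $\chi$ be a cutoff function which equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$, and set $\e_e = \e w_e$. Replace the two graphs by
\[
z = \big(1 - \chi(|y|/\e^{2/3})\big) f_\pm(y) \ \pm\ \chi(|y|/r_0)\, \e_e\, {\rm arccosh}(|y|/\e_e), \qquad |y| \geq \e_e .
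\]
Doing this at every contact gives a connected embedded surface $S = S_\e$. It is a catenoid where $|y| \leq \e^{2/3}$, and we let $\gamma_e$ be the waist of this catenoid, with conormal $d_e$. For $2\e_e \leq |y| \leq 5r_0$, the vertical distance between the two sheets is at least
\begin{equation}
c\,(\e + |y|^2) \ \geq \ c\, \e^{1/4}\, |y|^{3/2}.
\label{eq:gap}
\end{equation}

Let $r$ be the minimum of $r_0$ and the distance to the nearest contact. On $S$, and also on $\Sigma$ with the contacts removed, we define the space $\calC^{j,\al}_\delta$. Its norm is the supremum of $r^{-\delta}$ times the scale invariant $\calC^{j,\al}$ norm on intrinsic balls of radius $r/10$, with an extra factor $e^{\mu t}$ on the ends of $M$. No decay is imposed along the rays.

\subsection{Deformations}

Normal graphs of functions in $\calC^{2,\al}_{3/2}$ barely move the necks, so we introduce additional parameters. Fix loops $\gamma_i$ on the ends of $M$ lying beyond all contacts, and arrange that $p \in \RR^{6k}$ only affects the ends beyond these loops. We also fix:
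\begin{itemize}
\item for each contact, a cutoff function $\chi_e$ on $S$ which equals $1$ for $|y| \leq 3r_0$ and is supported in $|y| \leq 4r_0$, and the vector field $\vartheta_e = \chi(|x|/\sqrt\e)\, x$, where $x = (y,z)$;
\item for each ball $s$, a nonzero function $\zeta_s \geq 0$ on its boundary, supported away from the $\chi_e$;
\item for each ball $s$ of a ray, a function $\psi_s$ on $S$ which equals $1$ on the part of the ray beyond the equatorial band of $s$, and vanishes on the other side of this band.
\end{itemize}
These are chosen periodically along each ray. Let $\xi = (u,p,Y,a,\tau,b)$, where $u \in \calC^{2,\al}_{3/2}(S)$, the $Y_e$ are Killing fields, $a_e \in \RR$ and $\tau_s, b_s \in \RR^3$. We measure $Y_e$ by its value and derivative at $e$, and use the supremum norm for all sequences. For $\xi$ small, define
\[
X_\xi(x) = \exp\big(\chi_e(x) Y_e\big) \circ \exp(a_e \vartheta_e)\, \big(x + u(x) N(x)\big) + \sum_s \psi_s(x)\, \tau_s ,
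\]
where $e$ is the contact nearest to $x$. Beyond the loops $\gamma_i$ we set $X_\xi = X_{p,u}$. Thus each neck can be moved rigidly and dilated. The translations $\tau_s$ accumulate along a ray, but at most one of them affects the mean curvature at any given point, and none affects the force of a waist.

Let $\Phi_e$ be the force of $X_\xi(\gamma_e)$ divided by $2\pi\e$. We define $\calG_\e(\xi)$ to have the following components:
\begin{enumerate}
\item[(a)] $H(X_\xi) - 1 - \sum_s \zeta_s \la b_s, N\ra \in \calC^{0,\al}_{-1/2}(S)$;
\item[(b)] for each core ball, the sum of $\pm \Phi_e$ over its contacts, the sign being $+$ when $d_e$ points out of the ball;
\item[(c)] for each contact of a ray, $\Phi_e - w_e d_e$;
\item[(d)] for $i < k$, the force of $X_\xi(\gamma_i)$ minus $F_i^\e$.
\end{enumerate}
If $M$ is empty, then $p$ and (d) are absent, and we omit (b) for one core ball $s_0$.

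\subsection{The size of the error}

Let $Z$ be the function on $\Sigma$ which is the sum of the normal component of $\sum \chi_e Y_e + \sum \psi_s \tau_s$ and the element of $W$ determined by $p$. Then $JZ$ is supported where $S$ and $\Sigma$ coincide. Let $\calD_\e$ be the linear map whose component (a) is
\begin{equation}
-\tfrac12\, Ju - \tfrac12\, JZ - \sum_s \zeta_s \la b_s, N\ra ,
\label{eq:D1}
\end{equation}
whose components (b) and (c) are $\sum \pm\sigma_e$ and $\sigma_e$, where
\begin{equation}
\sigma_e = w_e \big(a_e d_e + \nabla_{d_e} Y_e\big),
\label{eq:D2}
\end{equation}
and whose component (d) is $\dot F_i(u)$.

\begin{lemma}
As $\e \to 0$, we have $\|\calG_\e(0)\| = O(\e^{1/3})$ and $\|D\calG_\e(0) - \calD_\e\| \to 0$. The second derivative of $\calG_\e$ is bounded on a fixed ball, uniformly in $\e$.
\label{le:err}
\end{lemma}
{\bf Proof:} For $|y| \leq 2\e^{2/3}$, the mean curvature of $S$ is bounded, which contributes $O(\e^{1/3})$ to the norm. For $2\e^{2/3} \leq |y| \leq r_0$, each sheet is the sum of a graph with $H=1$ and a graph with $H = 0$. The error comes only from the mixed nonlinear terms, and is $O(\e + \e^2/|y|^2)$. For $r_0 \leq |y| \leq 2r_0$ it is $O(\e|\log \e|)$. Moreover $\Phi_e = w_e d_e + O(\e)$ at $\xi = 0$, so the other components are $O(\e)$.

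Where $r \leq 3\sqrt\e$, the mean curvature of $\exp(a_e\vartheta_e)(S)$ and its derivatives in $a_e$ are $O(|\log\e|)$. This is clear where the flow is a dilation. In the transition region, the sheets are graphs of size $O(\e|\log\e|)$ at scale $\sqrt\e$, and the flow preserves the plane $z=0$. These derivatives therefore have norm $O(\e^{1/4}|\log \e|)$.

Next, $\Phi_e$ is a uniformly smooth function of $a_e$, $Y_e$ and the restrictions of $u/\e$ and $\nabla u$ to $\gamma_e$. These restrictions are $O(\e^{1/2}\|u\|)$. Together with the previous paragraph, this gives the second assertion.

Finally, $r\,H(X_\xi)$ is a uniformly smooth function of $u/r$, $\nabla u$, $r\nabla^2 u$ and the parameters, and these three arguments are $O(r^{1/2}\|u\|)$. Every term in the second derivative of $H$ which involves $u$ is therefore $O(r^{-1/2})$, as required. The remaining terms have just been estimated or are supported where $r = r_0$. \hfill $\Box$

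\section{Linear estimates}

Formulas (\ref{eq:D1}) and (\ref{eq:D2}) also define an operator $\calD_0$ on $\Sigma$, acting on the same parameters and on $u \in \calC^{2,\al}_{3/2}(\Sigma)$.

\begin{lemma}
$\calD_0$ has a bounded right inverse.
\label{le:outer}
\end{lemma}
{\bf Proof:} Let $f \in \calC^{0,\al}_{-1/2}$ be the prescribed component (a). We first solve
\[
-\tfrac12 J\phi = f + \sum_s \zeta_s \la b_s,N\ra
\]
on each component of $\Sigma$, across the contacts. On a sphere, the kernel of $J$ consists of the functions $\la c, N\ra$, and a unique $b_s$ makes the right side orthogonal to it. On $M$, we subtract local solutions near the contacts and then use (\ref{eq:reg}), which also allows us to prescribe (d). The indicial roots of the Laplacian at a point are integers, so near each contact $\phi$ is the sum of an affine function and an element of $\calC^{2,\al}_{3/2}$. We are still free to add $\la c_s, N\ra$ to $\phi$ on each sphere $s$.

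We want to write $\phi = u + Z$. This requires, at each contact, one Killing field whose normal component has the same $1$-jet as $\phi$ on both sheets. Let $g_\pm = \phi/\la N, d_e\ra$ be the vertical variations of the two graphs. Consider a Killing field with value $(h,h_3) \in \RR^2 \times \RR$ at $e$, which turns $d_e$ with velocity $\dot d \in \RR^2$. It gives
\[
g_\pm = h_3 - \la A_\pm h + \dot d, y \ra + O(|y|^2).
\]
Since $A_+ - A_-$ is invertible, a suitable field exists if and only if $g_+(0) = g_-(0)$. It is unique if it is required not to rotate about $d_e$.

Now translate the two sheets by $c_+$ and $c_-$, with the convention that $c = 0$ on $M$. This adds $\la c_+ - c_-, d_e\ra$ to $g_+(0) - g_-(0)$. It adds $P_e(c_+ - c_-)$ to $\dot d$, where $P_e$ is the projection onto $d_e^\perp$ followed by the positive definite matrix $(A_+^{-1} - A_-^{-1})^{-1}$. Set
\[
\sigma_e' = w_e\big(a_e d_e + P_e(c_+ - c_-)\big).
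\]
We must therefore choose the $c_s$ and $a_e$ so as to give prescribed bounded values to $\la c_+ - c_-, d_e\ra$ at every contact, to $\sigma'_e$ at every contact of a ray, and to $\sum \pm \sigma_e'$ at every core ball.

At a contact of a ray, these equations determine $a_e$ and $c_+ - c_-$, with uniform bounds. What remains is a finite square system for the core; if $M$ is empty, we set $c_{s_0} = 0$ and there is no balancing equation at $s_0$. Consider a solution of the homogeneous system. Taking the inner product of each balancing equation with $c_s$ and summing gives
\[
\sum_e w_e \la P_e(c_+ - c_-), c_+ - c_-\ra = 0 .
\]
Hence $c_+ = c_-$ at each contact of the core, and all the $c_s$ vanish by connectedness. The weights $w_e a_e$ then balance the core balls (including $s_0$, by summation), so they vanish by (iv). The system is therefore invertible.

Along a ray, let $\tau_s$ be the difference between $c_s$ and the preceding translation, except that $\tau_s = c_s$ for the first ball. After subtracting $\sum \psi_s \la \tau_s, N\ra$ from $\phi$, the matching Killing fields $Y_e$ are uniformly bounded, and so is $u = \phi - Z$ in $\calC^{2,\al}_{3/2}$. \hfill $\Box$

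\begin{proposition}
For small $\e$, $D\calG_\e(0)$ has a right inverse with norm bounded independently of $\e$.
\label{pr:lin}
\end{proposition}
{\bf Proof:} On the catenoid of waist $1$, in conformal coordinates,
\[
J = \cosh^{-2} t\, \big(\del_t^2 + \del_\theta^2 + 2\cosh^{-2} t\big).
\]
This has a bounded right inverse from $(\cosh t)^{-1/2}\calC^{0,\al}$ to $(\cosh t)^{3/2}\calC^{2,\al}$, cf.\ \cite{MP}. Indeed, on the Fourier modes $0, \pm 1$ one integrates the ordinary differential equation from $t=0$, using $3/2 > 1$. On the sum of the other modes, one applies the maximum principle to the $L^2(d\theta)$ norm, using
\[
(\del_t^2 - 4 + 2\cosh^{-2}t)(\cosh t)^{3/2} \leq -\tfrac12 (\cosh t)^{3/2}.
\]
By scaling, the Jacobi operator of the catenoid of waist $\e_e$ has a right inverse $\calC^{0,\al}_{-1/2} \to \calC^{2,\al}_{3/2}$ whose norm is bounded independently of $\e$.

Given data with component (a) equal to $f$, write $f = f_1 + f_2$, where $f_1 = \chi(r/\sqrt\e) f$. Solve $-\frac12 Ju_1 = f_1$ on each catenoid. Apply Lemma~\ref{le:outer} to $f_2$ and the remaining data, obtaining $u_2$ and all the parameters. Transfer $u_1$ and $u_2$ to $S$ by vertical projection, and set $u = \chi_1 u_1 + \chi_2 u_2$. Here $\chi_1$ decreases from $1$ to $0$ on $2\sqrt\e \leq r \leq \e^{1/4}$, and $\chi_2$ increases from $0$ to $1$ on $\e^{3/4} \leq r \leq \sqrt\e$. Taking these to be functions of $\log r/\log \e$, their derivatives with respect to $r\del_r$ are $O(1/|\log\e|)$.

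On the support of $\chi_1$, the metric and second fundamental form of $S$ differ from those of the catenoid by $o(1)$ in the scale invariant sense. On the support of $\chi_2$, they differ from those of $\Sigma$ by $o(1)$. We thus have a uniformly bounded right inverse of $\calD_\e$ up to an error of norm $o(1)$. Lemma~\ref{le:err} and a Neumann series complete the proof. \hfill $\Box$

\section{Proof of Proposition \ref{pr:glue}}

By Lemma~\ref{le:err}, Proposition~\ref{pr:lin} and the contraction mapping principle, the equation $\calG_\e(\xi) = 0$ has a solution with $\|\xi\| = O(\e^{1/3})$, and $D\calG_\e(\xi)$ is still surjective. Let $M_\e = X_\xi(S)$.

Let $S_s$ be the piece of $S$ which corresponds to the ball $s$ and is bounded by waists. By (b) and (c), the forces on the boundary of $X_\xi(S_s)$ add up to zero. If $M$ is empty, this also holds for $s_0$, by summing over the core and using (\ref{eq:total}). Hence (\ref{eq:flux}) gives $\int \zeta_s \la b_s, N\ra N_\xi = 0$, where $N_\xi$ is the normal of $X_\xi$. Since $N_\xi$ is close to $N$, we get $b_s = 0$. Thus $H = 1$. All forces have the required values; for the $k$-th end of $M$ this follows from (\ref{eq:flux}) and (\ref{eq:total}).

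We next check embeddedness. Near a contact, $M_\e$ is the image of the normal graph of $u$ by a diffeomorphism of $\RR^3$. This graph is $\calC^1$-close to $S$ at each scale $r$, and $|u| \leq C\e^{1/3} r^{3/2}$. By (\ref{eq:gap}), its two sheets are disjoint. It follows that the image of any fixed compact part of $S$ is embedded when $\e$ is small.

The ends coming from $M$ are small graphs over unduloids whose axes converge. On a ray, all the waists have the same axis, which has direction $d$. The torque of a waist about its own center is $O(\e^2)$ and its force has length $2\pi \e w$, so this axis passes within $O(\e)$ of every waist. Consecutive waists differ by $2d + o(1)$. The corresponding end is therefore embedded and proper, and lies within $1 + o(1)$ of its axis, which converges to that of the ray. We apply the proposition only when each $F_i^\e$ is parallel to $F_i$, and we assume this whenever an end of $M$ has the same direction as another end or ray. Then (v) shows that the ends are disjoint outside a fixed ball. So $M_\e$ is a CMC surface. The convergence statements follow from $\|\xi\| \to 0$ and the definition of $X_\xi$.

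It remains to see that $M_\e$ is regular. Let $f$ be smooth with compact support on $M_\e$, and assign to the ends vectors $G_E$ with $\sum G_E = \int f N_\xi$. Suppose for a moment that $J\phi = f$, and that $\phi$ changes the force far out on each end $E$ by $G_E$. The linearization of (\ref{eq:flux}) would then determine the variations of (b), (c) and (d) in terms of $f$ and the $G_E$. These values are bounded, because they are eventually constant along each ray.

Now use the surjectivity of $D\calG_\e(\xi)$ to find a variation of $\xi$ which produces exactly these values, and which changes (a) by $-f/2$. The linearization of (\ref{eq:flux}) on $S_s$ shows, as above, that $\dot b_s = 0$. The normal component $\phi$ of the variation of $X_\xi$ therefore does solve $J\phi = f$, with force variations $G_E$. It grows at most linearly.

If $\phi'$ is a Jacobi field in $L^2$, it decays exponentially, so $\int f \phi' = \int (J\phi)\, \phi' = 0$ for every $f$. Hence $M_\e$ is nondegenerate, and the case $f = 0$ shows that it is regular. \hfill $\Box$

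\section{Proof of Theorem 1}

Fix a closed balanced set $\Lambda$ with linear span $V$. We call a regular CMC surface $M$ {\it admissible} if $\Lambda(M) \subset \Lambda$, all its end forces have length less than $\kappa$, and ends with the same direction have axes more than $10$ apart.

Suppose that $M$ is admissible or empty, and consider a network on $M$ whose rays have directions in $\Lambda$ and satisfy
\begin{equation}
\sum_{\rm rays} w\, d \ \in \ {\rm span}\, \Lambda(M).
\label{eq:span}
\end{equation}
Then (\ref{eq:total}) can be solved with each $F_i^\e$ a multiple of $F_i$. Proposition~\ref{pr:glue} then gives an admissible surface whose limit set is the union of $\Lambda(M)$ and the directions of the rays.

\subsection{The first surface}

Consider a finite tree in $\RR^3$, made of segments and half-lines with positive weights. Suppose that it is embedded and balanced at each vertex, that all its angles exceed $60^\circ$, and that its segments have integer lengths. After dilating it by a large even integer and placing balls along it, we obtain a network on the empty surface. Condition (iv) holds because the core is a tree.

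Let $G_1 + G_2 + G_3 = 0$ be pairwise nonparallel vectors. If all three angles exceed $60^\circ$, they define such a tree with one vertex. Otherwise, say the angle between $G_2$ and $G_3$ is at most $60^\circ$. Then
\[
G_2 = -\beta G_1 + G, \qquad G_3 = -(1-\beta) G_1 - G, \qquad G \perp G_1, \quad 0 < \beta < 1 .
\]
Take a segment in the direction of $G$, with weight $|G|$. Attach half-lines with weighted directions $G_2$ and $\beta G_1$ at its head, and $G_3$ and $(1-\beta) G_1$ at its tail. This is an embedded balanced planar tree whose angles are at least $90^\circ$. Only the direction of $G_1$ occurs twice.

By Carath\'eodory's theorem, there is a relation $G_1 + \cdots + G_m = 0$, $2 \leq m \leq 4$, among positive multiples of points of $\Lambda$, any $m-1$ of which are linearly independent. If $m = 2$ we use a straight line, and if $m=3$ the tree just constructed.

If $m=4$, we may assume that $\la G_1, G_2\ra < 0$. Set $G_0 = G_1 + G_2$, and construct the tree $T$ for $(G_0, G_3, G_4)$ and the tree $T'$ for $(G_1,G_2,-G_0)$. The latter has only one half-line in the direction $-G_0$. Truncate each half-line of $T$ with direction $G_0$, and continue it by a copy of $T'$ with proportional weights. The plane of each copy meets the plane of $T$ along the line through this half-line, and the copy meets that line only within the half-line. If there are two copies, they lie in distinct parallel planes. The resulting tree is therefore embedded.

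In all cases we obtain an admissible surface.

\subsection{Three attachments}

Let $M$ be admissible, $D = \Lambda(M)$, and $v \in \Lambda - D$. Seen from far away, $M$ is the cone $\RR^+ D$. We attach to this cone one of the following figures. Each carries positive balanced weights, unique up to a factor.
\begin{enumerate}
\item[(I)] If $\omega \in D$ and $|\la \omega, v\ra| \leq 1/4$, take the half-line $\omega + \RR^+ v$. Its foot is $\omega$.
\item[(II)] If $\omega \in D$ and $-1 < \la \omega, v\ra < -1/4$, let $n$ be the unit vector in the direction of $v - \la \omega,v\ra \omega$. Take the segment from the foot $\omega$ to $\omega + n$, and the half-lines from $\omega + n$ with directions $v$ and $\omega$.
\item[(III)] If $\omega_1 \neq \omega_2$ lie in $D$ and $\la \omega_i, v\ra > 0$, let the feet be $q_i = \omega_i/\la \omega_i, v\ra$. Let $e_1 = -e_2$ be the unit vector from $q_1$ to $q_2$, which is orthogonal to $v$. Choose $\varphi_i \in (0^\circ, 60^\circ)$ so that
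\begin{equation}
d_i = \cos\varphi_i\, e_i + \sin\varphi_i\, v \qquad \mbox{satisfies} \qquad |\la d_i, \omega_i\ra| < 0.4 ,
\label{eq:legs}
\end{equation}
assuming that this is possible. The half-lines $q_i + \RR^+ d_i$ meet at a point $q = q_i + \ell_i d_i$. Take the two segments $[q_i,q]$ and the half-line $q + \RR^+ v$.
\end{enumerate}
All angles at the vertices of these figures exceed $60^\circ$. We call a figure {\it free} if it meets $\RR^+ D$ only at its feet.

\begin{lemma}
Let $\Gamma$ be a disjoint union of dilates of finitely many free figures. For large $R$, there is a network on $M$ at bounded distance from $R\,\Gamma$ whose rays have the same directions and weights as the half-lines of $\Gamma$.
\label{le:realize}
\end{lemma}
{\bf Proof:} Consider a foot $q_0 \in \RR^+\omega$, from which $\Gamma$ leaves in the direction $d$. Among the ends of $M$ with direction $\omega$, choose one whose axis is farthest in the direction $d - \la d,\omega\ra\omega$. On this end choose a band as in Lemma~\ref{le:feet}, at bounded distance from $Rq_0$. In cases (I) and (II), start a string of balls at the point of the band where $N = d$, and round the length of the segment in (II).

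In case (III), let $x_i$ be the inverse Gauss maps of the two bands, and choose odd integers $L_i = R\ell_i + O(1)$. We need unit vectors $d_i'$ near $d_i$ with
\[
x_1(d_1') + L_1 d_1' = x_2(d_2') + L_2 d_2', \qquad \det(d_1', d_2', v) = 0 .
\]
After dividing the first equation by $R$, this system is $O(1/R)$-close in $\calC^1$ to
\[
q_1 + \ell_1 d_1' = q_2 + \ell_2 d_2', \qquad \det(d_1',d_2',v) = 0 .
\]
The solution $(d_1,d_2)$ of the latter is nondegenerate. Indeed, the first equation linearizes to $\ell_1 \dot d_1 = \ell_2 \dot d_2 = \lambda\nu$, where $\nu$ is normal to the plane of the figure. The second then gives $\lambda \det(\nu, q_1 - q_2, v) = 0$, so $\lambda = 0$. Hence the required $d_i' = d_i + O(1/R)$ exist. The two strings end in a common ball, which can be balanced with positive weights against a ray in the direction $v$. Since the strings are not parallel, (iv) holds.

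Because the figures are free and disjoint, for large $R$ the network can come near $M$ only close to a foot, and only along ends with direction $\omega$. It meets the chosen end only at the contact, by Lemma~\ref{le:feet}. Its projection to $\omega^\perp$ is there a segment which leaves the chosen axis and, up to an angle $o(1)$, moves away from all the parallel axes. These are more than $10$ away, so it misses the other ends. Finally, (v) holds because any new ray with the direction of another ray or end is at distance comparable to $R$ from it. \hfill $\Box$

\medskip

Call $\omega \in D - \{-v\}$ {\it visible} from $v$ if the shortest arc from $v$ to $\omega$ contains no other point of $D$. Figures (I) and (II) lie in the sector spanned by $\omega$ and $v$, so they are free when $\omega$ is visible.

Figure (III) can be made free whenever $\omega_1$ and $\omega_2$ are visible and (\ref{eq:legs}) can be satisfied. To see this, project from the origin to the plane $\la \cdot, v\ra = 1$. The figure becomes the three segments joining the projection $q'$ of $q$ to $q_1$, $q_2$ and $v$. If these three points are collinear, then by visibility $v$ lies between $q_1$ and $q_2$, and no other point of $D$ projects to this segment. If they are not collinear, then $q'$ ranges over an open set as $\varphi_1$ and $\varphi_2$ vary, and a generic choice works.

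\begin{lemma}
There is an admissible surface $M_0$ such that $\Lambda(M_0)$ spans $V$.
\end{lemma}
{\bf Proof:} Suppose that $M$ is admissible and $U = {\rm span}\, D \neq V$. Since $\Lambda$ is balanced, there are $v_i \in \Lambda - U$ and $w_i > 0$ with $\sum w_i v_i \in U$. Take a minimal such family, so that the sets $U + \RR^+ v_i$ meet only along $U$. As $D$ is balanced, there is for each $i$ an $\omega_i \in D$ with $\la \omega_i, v_i\ra \leq 0$. It is visible from $v_i$, since the arc joining them leaves $U$.

The corresponding figure (I) or (II) lies in $U + \RR^+ v_i$ and meets $U$ only at its foot. After dilating by distinct factors, these figures are disjoint. Give the half-line with direction $v_i$ the weight $w_i$. Then (\ref{eq:span}) holds, and we obtain an admissible surface whose limit set has larger span. Repeat if necessary. \hfill $\Box$

\medskip

From now on $D$ spans $V$, so that (\ref{eq:span}) is automatic.

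\begin{lemma}
For every $v \in \Lambda - D$ there is a free figure. If two points of $D$ are visible from $v$ and lie within an angle $\rho \leq 10^\circ$ of it, this figure can be chosen in the cone of angle $\rho$ about $v$.
\label{le:free}
\end{lemma}
{\bf Proof:} In the second situation, (\ref{eq:legs}) holds whenever $\varphi_i < 10^\circ$, since $2\sin 10^\circ < 0.4$. Figure (III) lies in the convex cone spanned by $\omega_1$, $\omega_2$ and $v$.

In general, if some visible $\omega$ has $\la \omega, v\ra \leq 1/4$, we use (I) or (II). Otherwise every visible point makes an angle less than $76^\circ$ with $v$. The projections of the points of $D$ to $v^\perp$ are not all zero and have a vanishing positive combination. Each nonzero projection is a positive multiple of the projection of a visible point. Hence there are visible $\omega_1, \omega_2$ whose projections have negative inner product.

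Let $\al_i$ be the angle between $\omega_i$ and $v$. Then $-\sin\al_i \leq \la e_i, \omega_i\ra \leq 0$. So $\la d_i,\omega_i\ra$ is nonpositive at $\varphi_i = 0$, and is at least $\sin(55^\circ - \al_i) > -0.4$ at $\varphi_i = 55^\circ$. By continuity, (\ref{eq:legs}) can be satisfied. \hfill $\Box$

\medskip

We can therefore add the points of $\Lambda$ one at a time. This proves Theorem 1 when $\Lambda$ is finite.

\subsection{Passage to the limit}

Suppose that $\Lambda$ is infinite. Call a nonisolated point of $\Lambda$ a {\it tip} if, near this point, $\Lambda$ is contained in a great circle arc issuing from it. There are only countably many tips, since each is one of the two extreme points of $\Lambda \cap B$ for some $B$ in a countable base such that $\Lambda \cap B$ lies on an arc. Choose distinct points $v_1, v_2, \ldots \in \Lambda - \Lambda(M_0)$ so that the union of the sets
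\[
D_j = \Lambda(M_0) \cup \{v_1, \ldots, v_j\}
\]
is dense in $\Lambda$ and contains every tip.

\begin{lemma}
For each $\rho > 0$ and all large $j$, two points of $D_{j-1}$ are visible from $v_j$ and lie within an angle $\rho$ of it.
\label{le:near}
\end{lemma}
{\bf Proof:} Suppose not, for some small $\rho$. Then along a subsequence, all points of $D_{j-1}$ within $\rho$ of $v_j$ lie on a single arc issuing from $v_j$, and $v_j \to v_\infty$. Let $B$ be the open disc of radius $\rho/2$ about $v_\infty$. For large $j$, the set $D_{j-1} \cap B$ contains two fixed points, so all these arcs lie on one great circle. By density, $\Lambda \cap B$ lies on this circle.

Order the arc of this circle in $B$. Passing to a further subsequence and reversing the order if necessary, we have $\omega < v_j$ for all $\omega \in D_{j-1} \cap B$. Letting $j \to \infty$ and using density, we get $\omega \leq v_\infty$ for all $\omega \in \Lambda \cap B$. Thus $v_\infty$ is a tip, and lies in $D_{j-1}$ for large $j$. But then $v_\infty < v_j \leq v_\infty$. \hfill $\Box$

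\medskip

We now construct admissible surfaces $M_j$ with $\Lambda(M_j) = D_j$. Given $M_{j-1}$, choose $R_j > 4R_{j-1}$ so that $M_{j-1} \cap B(R_{j-1})$ lies in one component of $M_{j-1} \cap B(R_j/2)$. Here $R_0 = 1$ and $B(R)$ is the ball about the origin. Lemmas \ref{le:realize}, \ref{le:free} and \ref{le:near} give a network $\calN_j$ on $M_{j-1}$ which adds the direction $v_j$, lies outside $B(2R_j)$, and is contained in the cone of angle $\rho_j$ about $v_j$, where $\rho_j \to 0$.

Apply Proposition~\ref{pr:glue} with $\e$ so small that the following hold, for a number $\delta_j \leq 2^{-j-2}$ which we are free to choose:
\begin{itemize}
\item in $B(R_j)$, the surface $M_j$ is a normal graph over $M_{j-1}$ with $\calC^j$ norm less than $\delta_j$;
\item each point $x$ of either $M_j$ or $M_{j-1} \cup \del\calN_j$ is within $\delta_j(1+|x|)$ of the other set.
\end{itemize}
If the $\delta_j$ decrease rapidly enough, then on every ball the $M_j$ converge smoothly, with multiplicity one, to an embedded surface. The limit $M$ is properly embedded and has $H=1$. It is connected by the choice of the $R_j$.

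Fix $i$ and let $\eta_i = 2\sum_{j > i}\delta_j$. By the second property, each $x \in M$ is within $\eta_i(1+|x|)$ of $M_i \cup \bigcup_{j>i}\calN_j$. Each $x \in M_i$ is also within $\eta_i(1+|x|)$ of $M$. Hence $\Lambda(M)$ lies within an angle $2\eta_i + \sup_{j>i}\rho_j$ of $\Lambda$, and $D_i$ lies within an angle $2\eta_i$ of $\Lambda(M)$. Letting $i \to \infty$ gives $\Lambda(M) = \Lambda$. This proves Theorem 1.

\section{Unbalanced limit sets}

We prove Theorem 2 by Alexandrov reflection. The use of slightly tilted planes to gain compactness comes from \cite{KKS}.

Let $M$ be a CMC surface with limit set $\Lambda$. The region $\Omega$ contains no ball of radius greater than $1$, since such a ball could be moved until it touched $M$ from inside. Hence $\Ob$ also has limit set $\Lambda$.

For a unit vector $e$, an {\it $e$-pair} is a pair of points $x \in \Omega$, $q \notin \Omega$ with $q - x \in \RR^+ e$. Its {\it level} is $\frac12\la x+q, e\ra$.

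\begin{lemma}
Let $(x_n,q_n)$ be $e_n$-pairs converging to $(x,q)$, with $e_n \to e$ and with levels tending to $\lambda$. Suppose that every $e$-pair whose first point is near $x$ has level at least $\lambda$. Then $M$ is symmetric about the plane $\la \cdot, e\ra = \lambda$.
\label{le:touch}
\end{lemma}
{\bf Proof:} The point $x$ lies on or below this plane, and $q$ is its mirror image. By hypothesis, the points of $\Omega$ near $x$ and below the plane reflect into $\Ob$. Also $x \in M$, since otherwise $(x - \tau e, q)$ would be a pair of lower level for small $\tau > 0$.

If $x \neq q$, it follows that $q \in M$ and that the mirror image of $M$ touches $M$ from inside at $q$. If $x = q$, then $\la N, e\ra \geq 0$ at $x$, because the segments $[x_n,q_n]$ leave $\Omega$. Strict inequality would make $(x - \tau e, x)$ a pair of lower level, so $e$ is tangent to $M$ at $x$. The interior maximum principle in the first case, and the boundary maximum principle in the second, show that $M$ and its mirror image share an open set. Being connected, analytic and properly embedded, they coincide. \hfill $\Box$

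\medskip

\noindent {\bf Proof of Theorem 2:} Use coordinates $(y,z)$, and suppose that $\Lambda \subset \{z \geq 0\}$ contains no closed half of the equator. It suffices to show that $\Lambda$ is invariant under $z \mapsto -z$. We call $\del_z$-pairs vertical.

There is at least one vertical pair. Otherwise the Jacobi field $\la N, \del_z\ra$ would be nonpositive. It cannot vanish identically, since $-\del_z \notin \Lambda$. So $M$ would be stable, whereas a complete stable surface of constant mean curvature in $\RR^3$ is a plane or a sphere \cite{LR}. Let $\lambda_0$ be the level of some vertical pair.

By hypothesis, there are finitely many horizontal directions outside $\Lambda$ such that the corresponding half-lines divide the $y$-plane into sectors of angle less than $\pi$. Choose a closed disc $B$ about the origin so large that the given pair lies over $B$, and that $z > \lambda_0 + 1$ at all points of $\Ob$ lying over these half-lines outside the interior of $B$. Let $B'$ be a larger concentric disc, and let $\lambda \leq \lambda_0$ be the infimum of the levels of the vertical pairs over $B'$. On the part of $\Ob$ over $B'$, the function $z$ is bounded below. Thus $\lambda$ is finite and minimizing sequences are bounded. If no vertical pair has level less than $\lambda$, then Lemma~\ref{le:touch} finishes the proof.

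Otherwise, for some $\tau > 0$, there is a vertical pair of level less than $\lambda - \tau$. It lies over the interior of a region $T$, obtained from one of the closed sectors by removing the interior of $B$. After a small translation of the pair, its second point lies outside $\Ob$. Let $h$ be the unit bisector of this sector, and let $e_t$ be the unit vector in the direction of $\del_z + t h$. For small $t > 0$, the infimum $\lambda_t$ of the levels of the $e_t$-pairs with first point over $T$ is then less than $\lambda - \tau$.

Every limit direction of the part of $\Ob$ over $T$ has positive inner product with $e_t$. So $\la \cdot, e_t\ra$ is proper and bounded below there, and a minimizing sequence of pairs converges to some $(x_t,q_t)$. We have $\la x_t, e_t\ra \leq \lambda_t < \lambda_0$, so for small $t$ the point $x_t$ does not lie over the straight sides of $T$.

If $x_t$ lies over the interior of $T$ for a sequence $t \to 0$, then by Lemma~\ref{le:touch}, $\Lambda$ is invariant under the reflections in the planes $e_t^\perp$. As $\Lambda$ is closed, it is invariant under $z \mapsto -z$.

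In the remaining case, $x_t$ lies over $\del B$ for all small $t$. Then $x_t$ and $q_t$ are bounded. We obtain $e_t$-pairs, with $t \to 0$, which converge to a limit over $\del B$ of level at most $\lambda - \tau$. All nearby vertical pairs lie over $B'$ and have level at least $\lambda$. So Lemma~\ref{le:touch} applies once more, now with $e = \del_z$. \hfill $\Box$

\medskip

\noindent {\bf Proof of Corollary 1:} In view of Theorem 1, we must show that an unbalanced limit set $\Lambda$ is borderline. There is a unit vector $e$ such that $\la \cdot, e\ra$ is nonnegative on $\Lambda$ and not identically zero. By Theorem 2, $\Lambda$ contains a closed half of the circle $e^\perp \cap S^2$. Suppose that $\la \cdot, e'\ra \geq 0$ on $\Lambda$ for another unit vector $e'$. Then $e' \neq -e$, and the hemisphere determined by $e + e'$ contains $\Lambda$, while its boundary meets $\Lambda$ in at most two points. This contradicts Theorem 2. \hfill $\Box$

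\section{Half-spaces?}

The simplest borderline sets are a closed hemisphere and the union of the equator with the north pole. We are not able to decide whether they are limit sets.

We suspect that they are, for the following heuristic reason. Attach a vertical ray of small weight to a horizontal doubly periodic CMC surface. The surface should respond like a stretched membrane and sag logarithmically, so that the force of the ray is absorbed at infinity without producing any limit direction below the equator. The proof of Theorem 2 does not exclude this, since there are no gaps in the equator along which to cut the plane into sectors. Our construction does not reach it either, because each of its intermediate surfaces has a balanced limit set contained in $\Lambda$. To settle these cases, one would need a version of Proposition~\ref{pr:glue} for networks with an infinite two-dimensional core.

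\end{document}
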